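\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\subjclass[2020]{Primary 46G20; Secondary 32D05, 32E05, 46B28}

\title{The Cartan--Thullen problem for separable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cartan--Thullen theorem fails in a separable reflexive Banach space. The space contains a bounded domain of holomorphy which is not the domain of existence of any function. It also contains a proper polynomially convex domain on which every holomorphic function is the restriction of an entire function.
\end{abstract}

\maketitle

\section{Introduction}

In 1932 Cartan and Thullen proved in \cite{CT} that domains of existence, domains of holomorphy and holomorphically convex domains in $\C^n$ are the same. In 1969 Hirschowitz \cite{H} found that in a nonseparable Banach space a domain of holomorphy need not be a domain of existence. Dineen \cite{Di} and Matos \cite{Ma} then obtained versions of the theorem for functions that are bounded on prescribed families of sets. For the algebra of all holomorphic functions, the theorem follows from the solution of the Levi problem, which was given by Gruman and Kiselman \cite{GK} for spaces with a Schauder basis and extended by Noverraz \cite{N} to separable spaces with the bounded approximation property. Josefson's counterexample to the Levi problem \cite{J}, like the example of Hirschowitz, depends on nonseparability. There remained the question whether, in an arbitrary separable Banach space, a holomorphically convex domain is a domain of holomorphy, and whether a domain of holomorphy is a domain of existence; see \cite[\S 11]{M} and \cite{SW}.

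\medskip

We answer both parts of this question in the negative. The examples are balanced domains in a single space, which is a quotient of an $\ell_p$ sum of finite dimensional spaces, $1<p<2$, and so is separable and reflexive. One of them is a domain of holomorphy on which every holomorphic function continues past some boundary point. Another is polynomially convex and is not the whole space, and yet all of its holomorphic functions are entire.

\medskip

Let us fix the terminology. Scalars are complex, and a domain is a nonempty connected open subset $\Omega$ of a Banach space $X$. Say that a family of holomorphic functions on $\Omega$ \emph{continues beyond} $\Omega$ if there are a domain $\Omega'\not\subset\Omega$ and a nonempty open set $W\subset\Omega\cap\Omega'$ such that each member of the family agrees on $W$ with a holomorphic function on $\Omega'$. We consider four conditions.
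\begin{enumerate}
\item[(I)] $\Omega$ is a \emph{domain of existence}: some holomorphic function on $\Omega$ does not continue beyond $\Omega$.
\item[(II)] For each sequence in $\Omega$ that converges to a point of $\partial\Omega$, some holomorphic function on $\Omega$ is unbounded on the sequence.
\item[(III)] $\Omega$ is a \emph{domain of holomorphy}: the family of all holomorphic functions on $\Omega$ does not continue beyond $\Omega$.
\item[(IV)] $\Omega$ is \emph{holomorphically convex}: the hull of each compact subset of $\Omega$ with respect to the holomorphic functions on $\Omega$ is compact.
\end{enumerate}
In every Banach space (I)$\Rightarrow$(II)$\Rightarrow$(III)$\Rightarrow$(IV) (Thm.~11.4, \cite{M}). Theorem \ref{main} shows that none of the three implications can be reversed in separable spaces. For a compact set $L\subset X$, we write $\widehat L$ for the set of $x\in X$ such that $|q(x)|\le\max_L|q|$ for all continuous polynomials $q$. It is a closed subset of the closed convex hull of $L$, so it is compact. We call $\Omega$ \emph{polynomially convex} if $\widehat L\subset\Omega$ for all compact $L\subset\Omega$. This implies (IV).

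\medskip

Any such example has to fail the bounded approximation property. The telescoping and the random signs in Lemma \ref{block} go back to the constructions of Enflo \cite{E} and Davie \cite{Da}, and the analytic terms there are Hardy martingales in the spirit of Garling \cite{G}. The earlier work closest in method is the recent proof by Liu and Shen \cite{LS} that $H^\infty$ fails the approximation property; see also Szwedek \cite{Sz}. Kernels on products of circles which compare the discretized pasts of two points, and which are telescoped modulo analytic corrections, already appear in \cite{LS}. Here we have to control all continuous polynomials at once, and we give the construction in full without using results from these papers.

\section{Counterexamples in a quotient of an $\ell_p$ sum of finite dimensional spaces}

Fix $1<p<2$. Let $S=\{0,1\}^{\mathbb N}$ with its usual probability measure, and let $C_n\subset C(S)$ be the space of functions of the first $n$ coordinates, which we regard as functions on $S_n=\{0,1\}^n$. For $g\in L_{p/2}(S)$ put
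$$[g]=\int_S|g|^{p/2}.$$
Then $[g+g']\le[g]+[g']$, $[\lambda^2g]=|\lambda|^p[g]$ and $[g]\le\|g\|_\infty^{p/2}$. The metric $[g-g']$ is complete on $L_{p/2}(S)$, and $C(S)$ is dense for it.

\medskip

Our domains will be defined by inequalities of the form $[P(x)]<1$, where $P$ is a quadratic polynomial with values in a space of functions on $S$. Four lemmas are required. The first two construct these polynomials, the third produces holomorphic functions, and the fourth continues them.

\begin{lm}\label{orders}
For every $m\ge1$ there are a set $\Lambda$ of $2^{m^2}$ linear functionals on $\mathbb R^{2m}$ and vectors $v(\ell,\ell')\in\{-1,0,1\}^{2m}$, defined for distinct $\ell,\ell'\in\Lambda$, such that
$$v(\ell',\ell)=-v(\ell,\ell')\qquad\text{and}\qquad \ell(v(\ell,\ell'))>0.$$
\end{lm}

\begin{proof}
For $b\in\{0,\dots,2^m-1\}^m$ and $u,w\in\mathbb R^m$ let
$$\ell_b(u,w)=\sum_{i=1}^m2^{i-1}u_i-\sum_{j=1}^m(b_j+\tfrac12)w_j.$$
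Let $j$ be the first index at which $b$ and $b'$ differ, and suppose that $b_j<b'_j$. Take for $u$ the binary digits of $b'_j$ and for $w$ the $j$th unit vector. Then $\ell_b(u,w)\ge\frac12$ and $\ell_{b'}(u,w)=-\frac12$, so we may put $v(\ell_b,\ell_{b'})=(u,w)=-v(\ell_{b'},\ell_b)$.
\end{proof}

\begin{lm}\label{block}
There is a constant $\kappa$ with the following property. For every $0<\epsilon<1$ there are a quotient $Y$ of an $\ell_p$ sum of a sequence of finite dimensional spaces, a bounded symmetric bilinear map $B:Y\times Y\to C(S)$, a unit vector $e\in Y$, a compact set $K\subset\{y\in Y:\|y\|\le\kappa\}$ and a Borel probability measure $\mu$ on $K$ such that, with $P(y)=B(y,y)$,
\begin{enumerate}
\item[(a)] $[P(y)]\le\|y\|^p$ for all $y\in Y$;
\item[(b)] $P(e)=-1$, while $P(y)=1$ and $B(e,y)=0$ for all $y\in K$;
\item[(c)] $\left|\int_K f\,d\mu\right|\le\sup_{\|y\|\le\epsilon}|f(y)|$ for every continuous polynomial $f:Y\to\C$.
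\end{enumerate}
\end{lm}

\begin{proof}
The measure $\mu$ will be the distribution of a uniformly convergent series of random vectors. We divide the construction into four steps, of which the first two do not depend on $\epsilon$.

\medskip

\textbf{Step 1} We set up the probability space and make some finite choices.

\medskip

Put
$$m_n=4^n,\qquad N_n=64^n,\qquad L_n=2^{9n^2},\qquad M_n=L_n^{(2m_n+1)2^{n+1}}.$$
Since $\log M_n=O(n^28^n)$, there is an absolute constant $n_0\ge3$ such that for $n\ge n_0$,
\begin{equation}\label{sizes}
M_{n+1}\le2^{m_n^2}\qquad\text{and}\qquad 4(M_n+1)^2\,2^nL_n\exp(-16^n/4)<1.
\end{equation}
Throughout the proof, the indices $n$ and $k$ are at least $n_0$. The sets of \emph{times}
$$T_n=\{(2j-1)2^{-n-1}:1\le j\le2^n\}$$
are pairwise disjoint, and $T_{\le n}=T_{n_0}\cup\dots\cup T_n$ has fewer than $2^{n+1}$ points. The proportion of the points of $T_n$ that lie in a subinterval of $[0,1]$ differs from the length of that interval by at most $2^{-n}$.

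For $t\in T_n$ let $\omega_t=(\zeta_t,z_t)$ be uniformly distributed on $\T\times\T^{2m_n}$, where $\T$ is the unit circle. We take all the $\omega_t$ independent, and write $\omega=(\omega_t)$ for a point of the product space. Divide $\T$ into $L_n$ equal half-open arcs. For $t\in T_n$, the \emph{cell} of $\omega_t$ is the list of the arcs that contain its coordinates. If $\zeta$ and $\zeta'$ lie in the same arc, and the same is true of corresponding coordinates of $z,z'\in\T^{2m_n}$, then
\begin{equation}\label{cells}
|\zeta^a-(\zeta')^a|\le2^{-n}\qquad\text{and}\qquad|z^v-(z')^v|\le2^{-n}
\end{equation}
for all integers $1\le a\le2^{8n^2}$ and all $v\in\{-1,0,1\}^{2m_n}$.

For $0<t<1$, the \emph{history} $H_n(t,\omega)$ is the list of the cells of those $\omega_u$ for which $u\in T_{\le n}$ and $u<t$. For fixed $t$ it takes at most $M_n$ values. We now make three choices for each $n$, and suppress their dependence on $n$.

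\medskip

First, we choose integers $1\le a_{s,l}\le2^{8n^2}$, for $s\in S_n$ and $1\le l\le N_n$, such that
\begin{equation}\label{diss}
\sum_{s,l}b_{s,l}a_{s,l}\ne0\quad\text{whenever $b_{s,l}\in\mathbb Z$ and }0<\sum_{s,l}|b_{s,l}|\le n.
\end{equation}
There are at most $(2^{7n+1}+1)^n<2^{8n^2}$ such families $b$. If the $a_{s,l}$ are chosen independently and uniformly, each sum vanishes with probability at most $2^{-8n^2}$, so some choice works.

\medskip

Second, with $\theta^0=(1,\dots,1)$, we choose $\theta^1,\dots,\theta^{M_n}\in\{-1,1\}^{N_n}$ such that
\begin{equation}\label{signs}
\Big|\frac1{N_n}\sum_{l=1}^{N_n}\theta^j_l\theta^{j'}_l\zeta^{a_{s,l}}\Big|\le2^{1-n}\qquad(0\le j<j'\le M_n,\ s\in S_n,\ \zeta\in\T).
\end{equation}
For independent random signs and fixed $j,j',s,\zeta$, Hoeffding's inequality, applied to the real and imaginary parts, shows that the left side exceeds $2^{-n}$ with probability at most $4\exp(-16^n/4)$. By \eqref{sizes}, some choice gives the bound $2^{-n}$ for all $j,j',s$ at one point of each arc, and then \eqref{signs} follows from \eqref{cells}. For each $t\in T_n$, label the values of $H_n(t,\cdot)$ by distinct numbers $j\in\{1,\dots,M_n\}$, and put $\theta(t,\omega)=\theta^j$ when $H_n(t,\omega)$ has label $j$.

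\medskip

Third, for each $t\in T_n$ we assign to the values $\eta$ of the finer history $H_{n+1}(t,\cdot)$ distinct functionals $\ell_\eta$ from Lemma \ref{orders}, with $m=m_n$. This is possible by \eqref{sizes}. We write $v(\eta,\eta')=v(\ell_\eta,\ell_{\eta'})$.

\bigskip

\textbf{Step 2} We define $B$ on a vector space and estimate it on certain random vectors.

\medskip

Let $F_n$ be the space of complex families $u=(u_{s,t,l})$, where $s\in S_n$, $t\in T_n$ and $1\le l\le N_n$. For $u,w\in F_n$ and $c\in C_n$, define $u\cdot w\in C_n$ and $cu\in F_n$ by
$$(u\cdot w)(s)=\frac1{2^nN_n}\sum_{t,l}u_{s,t,l}w_{s,t,l},\qquad(cu)_{s,t,l}=c(s)u_{s,t,l}.$$
On $F_n\oplus F_n$ put
$$B\big((u,w),(u',w')\big)=\tfrac12(u\cdot w'+w\cdot u').$$
Let $E_n$ be the space of complex families $x=(x_{t,\eta,\eta'})$, where $t\in T_n$ and $\eta,\eta'$ are \emph{distinct} values of $H_{n+1}(t,\cdot)$ that have the same cells at all times in $T_{\le n}$ before $t$. For $x,x'\in E_n$, let $B(x,x')$ be the constant function
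$$B(x,x')=2^{-n}\sum_{t,\eta,\eta'}x_{t,\eta,\eta'}\,x'_{t,\eta',\eta}.$$
Let $V$ be the algebraic direct sum of all the spaces $F_n\oplus F_n$ and $E_n$. Declaring these spaces mutually orthogonal, we get a symmetric bilinear map $B:V\times V\to C(S)$. Here too we write $P(x)=B(x,x)$.

Define $\phi_n(\omega),\psi_n(\omega)\in F_n$ and $A_n(\omega)\in E_n$ by
$$\phi_n(\omega)_{s,t,l}=\theta_l(t,\omega)\zeta_t^{a_{s,l}},\qquad\psi_n(\omega)_{s,t,l}=\zeta_t^{a_{s,l}},$$
$$A_n(\omega)_{t,\eta,\eta'}=\begin{cases}z_t^{v(\eta,\eta')}&\text{if }H_{n+1}(t,\omega)=\eta,\\0&\text{otherwise.}\end{cases}$$
In $F_n\oplus F_n$ consider the vectors
$$R_n=(\phi_n,\overline{\phi_n}),\qquad I_n=(\phi_n,-\overline{\phi_n}),\qquad\Psi_n=(\psi_n,\overline{\psi_n}).$$
Finally, put $D_{n_0}=R_{n_0}$, $D_{n+1}=I_n+A_n+R_{n+1}$ and
\begin{equation}\label{Phi}
\Phi_n=\sum_{k\le n}D_k=\sum_{k<n}\big((2\phi_k,0)+A_k\big)+R_n.
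\end{equation}
The polynomial $P$ vanishes at $(2\phi_k(\omega),0)$ and at $A_k(\omega)$, and $\phi_n\cdot\overline{\phi_n}=1$. Therefore
\begin{equation}\label{one}
P(\Phi_n(\omega))=1\qquad\text{for all $n$ and $\omega$}.
\end{equation}

We claim that there is an absolute constant $\gamma\ge1$ such that for all $n,k,\omega,\omega'$, at every point of $S$,
\begin{equation}\label{gram}
\begin{aligned}
|B(D_n(\omega),D_k(\omega'))|&\le\gamma\,2^{-(n+k)/2},\\
|B(\Psi_n(\omega),D_k(\omega'))|&\le\gamma\,2^{-k/2},\\
|B(\Psi_n(\omega),\Psi_k(\omega'))|&\le\gamma.
\end{aligned}
\end{equation}
All three expressions vanish when $|n-k|>1$, and the last one is at most $1$.

Fix $\omega$ and $\omega'$, and use a prime to indicate evaluation at $\omega'$. Let $\tau_n$ be the first $t\in T_{\le n}$ at which $\omega_t$ and $\omega'_t$ have different cells, with $\tau_n=1$ if there is none. Then $\tau_{n+1}\le\tau_n$, and $H_n(t,\omega)=H_n(t,\omega')$ exactly when $t\le\tau_n$. The value at $s$ of $g_n=\phi_n\cdot\overline{\phi_n'}$ is the average over $t\in T_n$ of the numbers
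$$\frac1{N_n}\sum_l\theta_l(t,\omega)\theta_l(t,\omega')\big(\zeta_t\overline{\zeta'_t}\big)^{a_{s,l}}.$$
For $t<\tau_n$ this number is within $2^{-n}$ of $1$, by \eqref{cells}. For $t>\tau_n$ its modulus is at most $2^{1-n}$, by \eqref{signs}. For $t=\tau_n$ its modulus is at most $1$. Hence $|g_n-\tau_n|\le4\cdot2^{-n}$, and so, with absolute implied constants,
\begin{equation}\label{RI}
\begin{aligned}
B(R_n,R_n')&=\operatorname{Re}g_n=\tau_n+O(2^{-n}),\\
B(I_n,I_n')&=-\operatorname{Re}g_n=-\tau_n+O(2^{-n}),\\
B(R_n,I_n')&=-i\operatorname{Im}g_n=O(2^{-n}).
\end{aligned}
\end{equation}
A time $t\in T_n$ contributes to $B(A_n,A_n')$ exactly when $\tau_{n+1}<t\le\tau_n$. Its contribution is then $2^{-n}z_t^v(z'_t)^{-v}$, where $v=v(H_{n+1}(t,\omega),H_{n+1}(t,\omega'))$. Using \eqref{cells} for $t<\tau_n$, we get
\begin{equation}\label{AA}
B(A_n,A'_n)=\tau_n-\tau_{n+1}+O(2^{-n}).
\end{equation}
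By \eqref{RI} and \eqref{AA},
\begin{align*}
B(D_{n+1},D'_{n+1})&=-\tau_n+(\tau_n-\tau_{n+1})+\tau_{n+1}+O(2^{-n})=O(2^{-n}),\\
B(D_n,D'_{n+1})&=B(R_n,I'_n)=O(2^{-n}).
\end{align*}
Since also $|B(D_{n_0},D'_{n_0})|\le1$, the first inequality in \eqref{gram} follows. The expression in the second is $B(\Psi_n,R_n')$ if $k=n$, is $B(\Psi_n,I_n')$ if $k=n+1$, and is zero otherwise. In the first two cases its modulus is at most $|\psi_n\cdot\overline{\phi'_n}|$, which is at most $2^{1-n}$ by the case $j=0$ of \eqref{signs}. This proves the claim.

\bigskip

\textbf{Step 3} We define the norm, the set $K$ and the measure $\mu$.

\medskip

Put $\delta=\epsilon/\sqrt{3\gamma}$. Since $p<2$, we can choose $r>2$ such that
\begin{equation}\label{r}
\frac{2r^p}{r^2-1}<\delta^p.
\end{equation}
Let $G_n\subset V$ consist of all the vectors $2^{n/2}D_n(\omega)$, to which we attach the \emph{weight} $1$, and all the vectors $c\Psi_n(\omega)$ with $c\in C_n$, $\|c\|_{L_p}\le1$ and $\|c\|_\infty\le r/\delta$, to which we attach the weight $|c|$. Note that $B(c\Psi_n,x)=cB(\Psi_n,x)$ for $x\in V$. So \eqref{gram} shows that if $x\in G_n$ and $x'\in G_k$ have weights $w$ and $w'$, then $|B(x,x')|\le\gamma ww'$ on $S$. Moreover $B(x,x')=0$ when $|n-k|>1$.

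The set $G_n$ is a bounded subset of a finite dimensional space. Let $Y_n$ be its span, normed by $\sqrt{3\gamma}$ times the Minkowski functional of the absolutely convex hull of $G_n$. Set $Z=(\sum Y_n)_p$, let $Z_0$ be the subspace of finitely supported sequences, and define $\sigma:Z_0\to V$ by $\sigma(x_n)_n=\sum_nx_n$.

Let $x=(x_n)_n\in Z_0$, and for $n$ in its support take $b_n>\|x_n\|/\sqrt{3\gamma}$. Write $x_n=\sum_j\lambda_jy_j$ with $y_j\in G_n$ and $\sum_j|\lambda_j|\le b_n$. Let $w_n$ be the sum over $j$ of $|\lambda_j|$ times the weight of $y_j$. Then $\|w_n\|_{L_p}\le b_n$, $\|w_n\|_\infty\le b_nr/\delta$ and
$$|P(\sigma x)|\le\gamma\sum_{|n-k|\le1}w_nw_k\le3\gamma\sum_nw_n^2\le3\gamma\Big(\sum_nw_n^p\Big)^{2/p}.$$
It follows that
\begin{equation}\label{bounds}
[P(\sigma x)]\le\|x\|^p\qquad\text{and}\qquad\|P(\sigma x)\|_\infty\le(r/\delta)^2\|x\|^2.
\end{equation}
By polarization, $(x,x')\mapsto B(\sigma x,\sigma x')$ extends to a bounded bilinear map from $Z\times Z$ to $C(S)$, and this map vanishes when one of its arguments is in $\overline{\ker\sigma}$. It therefore induces a bounded symmetric bilinear map, again called $B$, on
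$$\widetilde Y=Z/\overline{\ker\sigma}.$$
By \eqref{bounds}, property (a) holds on $\widetilde Y$.

Let $J:\sigma(Z_0)\to\widetilde Y$ send $\sigma x$ to the class of $x$. This is a well defined linear map which preserves $B$, and for all $\omega$ and all $c\in C_n$,
\begin{equation}\label{norms}
\begin{aligned}
\|JD_n(\omega)\|&\le\sqrt{3\gamma}\,2^{-n/2},\\
\|J(c\Psi_n(\omega))\|&\le\sqrt{3\gamma}\,\max\{\|c\|_{L_p},\ \delta\|c\|_\infty/r\}.
\end{aligned}
\end{equation}
Thus $J\Phi_n$ converges uniformly to a Borel map $\Phi$ with values in $\widetilde Y$, and $\|\Phi\|\le\kappa:=3\sqrt{3\gamma}$. Each $J\Phi_n$ has bounded finite dimensional range, so the closure $K$ of the range of $\Phi$ is compact. By \eqref{one}, $P=1$ on $K$. Let $\mu$ be the distribution of $\Phi$.

\bigskip

\textbf{Step 4} We prove (c).

\medskip

Extend $J$ in any way to a linear map from $V$ to $\widetilde Y$. Let $f$ be a continuous polynomial on $\widetilde Y$, and let $n\ge\deg f$. We first show that
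\begin{equation}\label{moments}
\E f(J\Phi_n)=\E f(J(c\Psi_n))\qquad\text{for every $c\in C_n$ with values in $\{-1,1\}$}.
\end{equation}
It is enough to show that each monomial $\pi$ of degree at most $n$ in the coordinates of $V$ has the same mean at $\Phi_n$ and at $c\Psi_n$. Call $\pi$ \emph{paired} if it involves only coordinates of $F_n\oplus F_n$, and each index $(s,t,l)$ occurs as often in the first copy of $F_n$ as in the second. The monomial $1$ is paired. A paired monomial is identically $1$ at both $\Phi_n$ and $c\Psi_n$. We check that every other monomial has mean zero at both.

Every coordinate of $V$ carries a time, so $\pi=\prod_t\pi_t$, where $\pi_t$ collects the coordinates with time $t$. Let $t$ be the last time for which $\pi_t$ is not paired. In $\pi(\Phi_n)$ the later factors equal $1$, and the earlier factors depend only on $(\omega_u)_{u<t}$. Fix these variables. This also fixes the histories at time $t$, and it remains to see that the integral of $\pi_t(\Phi_n)$ in $\omega_t$ is zero. We may assume that $\pi_t(\Phi_n)$ is not identically zero in $\omega_t$, and then \eqref{Phi} leaves two cases.

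If $t\in T_n$, then $\pi_t(\Phi_n)=\pm\zeta_t^a$, and $a\ne0$ by \eqref{diss}. If $t\in T_k$ with $k<n$, put $\eta=H_{k+1}(t,\omega)$. Then $\pi_t(\Phi_n)$ is a constant multiple of a nonempty product of positive powers of $\zeta_t$ and of characters $z_t^{v(\eta,\eta')}$, all with this same $\eta$. So it is a multiple of $\zeta_t^az_t^v$, where $a>0$ or $\ell_\eta(v)>0$. In both cases we have a multiple of a nontrivial character, and the integral is zero. The same argument applies to $c\Psi_n$, where only the first case occurs. This proves \eqref{moments}.

\medskip

Next we replace the signs by complex numbers which are usually zero. Put $\beta=2/(r^2-1)<1$. Let $\nu$ be the measure on $\C$ that has mass $1-\beta$ at the origin and is given on the circle $\xi=re^{i\vartheta}$ by
$$\Big(\beta+2\sum_{j=1}^\infty r^{-2j}\cos2j\vartheta\Big)\frac{d\vartheta}{2\pi}.$$
The density is nonnegative, so $\nu$ is a probability measure. The moment $\int\xi^j\,d\nu$ is $1$ for even $j\ge0$ and $0$ for odd $j$, just as for a random sign. The right side of \eqref{moments} is a holomorphic polynomial in the variables $c(s)$, $s\in S_n$, so its average over independent signs equals its average over independent variables with distribution $\nu$. Hence
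$$\E f(J\Phi_n)=\E_c\,\E f(J(c\Psi_n)),$$
where now the $c(s)$ have distribution $\nu$ and are independent of each other and of $\omega$.

We always have $\|c\|_\infty\le r$. Also $\|c\|_{L_p}^p$ is the average of $2^n$ independent copies of a bounded variable whose mean is $\beta r^p$, and $\beta r^p<\delta^p$ by \eqref{r}. So $\|c\|_{L_p}\le\delta$ with probability tending to $1$ as $n\to\infty$. By \eqref{norms}, the norm of $J(c\Psi_n)$ is at most $\epsilon$ on this event, and is at most $\sqrt{3\gamma}\,r$ in any case. Since $f$ is bounded on bounded sets,
$$\Big|\int_Kf\,d\mu\Big|=\lim_{n\to\infty}|\E f(J\Phi_n)|\le\sup_{\|y\|\le\epsilon}|f(y)|.$$

To finish, let $Y=\widetilde Y\oplus_p\C$, let $e=(0,1)$, and extend $B$ by $B((y,a),(y',a'))=B(y,y')-aa'$. Then (b) holds, (c) is preserved, and (a) follows from the subadditivity of $[\,\cdot\,]$.
\end{proof}

\begin{lm}\label{barrier}
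Let $Q_1,\dots,Q_k$ be continuous $2$-homogeneous polynomials from a Banach space into $C(S)$, and put $h(x)=\big(\sum_{j=1}^k[Q_j(x)]\big)^{1/p}$.
\begin{enumerate}
\item[(a)] If $L$ is compact and $x\in\widehat L$, then $h(x)\le\max_Lh$.
\item[(b)] If $h(x_m)<1$ for all $m$, $x_m\to x$ and $h(x)=1$, then some holomorphic function on $\{h<1\}$ is unbounded on $(x_m)_m$.
\end{enumerate}
\end{lm}

\begin{proof}
Define $h_m$ in the same way as $h$, but with each $Q_j(x)$ replaced by its conditional expectation onto $C_m$. These expectations are contractions on $C(S)$ that converge pointwise to the identity, so $h_m\to h$ uniformly on compact sets. We can write $h_m^p=\sum_i|u_i|^{p/2}$ with finitely many scalar continuous $2$-homogeneous polynomials $u_i$. Given a nonempty set $I$ of indices and positive integers $(d_i)_{i\in I}$ with sum $d$, the homogeneous polynomial
$$q=\prod_{i\in I}(d/d_i)^{2d_i/p}\,u_i^{d_i}$$
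satisfies $|q|^{1/(2d)}\le h_m$, by the inequality between the weighted geometric and arithmetic means. If $h_m(x)>0$, take $I=\{i:u_i(x)\ne0\}$ and let $d_i/d$ approach $|u_i(x)|^{p/2}/h_m(x)^p$. Then $|q(x)|^{1/(2d)}$ approaches $h_m(x)$. So $h_m$ is a supremum of functions of the form $|q|^{1/\deg q}$. This gives (a) for $h_m$, and in the limit for $h$.

\medskip

In (b) we have $h_m(x_m)\to1$. After discarding finitely many terms, we can choose nonconstant homogeneous polynomials $q_m$ with
$$|q_m|^{1/\deg q_m}\le h_m\qquad\text{and}\qquad0<|q_m(x_m)|^{1/\deg q_m}\to1.$$
Put $f_m=m\,(q_m/q_m(x_m))^m$. For each compact subset $L$ of $\{h<1\}$ there is $t<1$ such that $|f_m|\le mt^m$ on $L$ for all large $m$. So for every choice of signs, the series $f=\sum_m\pm f_m$ converges uniformly on compact sets and defines a holomorphic function on $\{h<1\}$. Choose the signs independently at random. Since $f_m(x_m)=m$, changing the $m$th sign shows that $|f(x_m)|\ge m$ with probability at least $\frac12$. By Fatou's lemma, with probability at least $\frac12$ this happens for infinitely many $m$.
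\end{proof}

For $k\ge1$ apply Lemma \ref{block} with $\epsilon_k=10^{-3^k}$, and call the resulting objects $X_k$, $B_k$, $P_k$, $e_k$, $K_k$ and $\mu_k$. For the rest of the paper,
$$X=\Big(\sum_{k=1}^\infty X_k\Big)_p.$$
We write $x=(x_k)_k$ and regard each $X_k$ as a subspace of $X$. The space $X$ is again a quotient of an $\ell_p$ sum of a sequence of finite dimensional spaces, so it is separable and reflexive.

\begin{lm}\label{extend}
Let $f$ be holomorphic on a balanced domain $\Omega\subset X$, let $\sum_nf_n$ be its Taylor series at $0$, and choose $b\ge1$ with $\|f_n\|\le b^n$ for $n\ge1$. Put $\rho(x)=\limsup_n|f_n(x)|^{1/n}$, and let $\Omega_f$ be the interior of $\{\rho\le1\}$.
\begin{enumerate}
\item[(a)] $\Omega_f$ is a balanced domain containing $\Omega$, and $f$ extends holomorphically to $\Omega_f$.
\item[(b)] Let $x\in X$, $\lambda,t>0$, $0<\delta<1$ and $k\ge1$, and suppose that
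\begin{equation}\label{inside}
x+\lambda\zeta y\in t\Omega\qquad\text{whenever $y\in K_k$ and $|\zeta-1|\le\delta$}.
\end{equation}
Then, with $\alpha=\log\delta/\log(\delta\epsilon_k)$,
\begin{equation}\label{three}
\rho(x)\le t^{1-\alpha}\big(b(\|x\|+2\lambda)\big)^\alpha.
\end{equation}
If the right side is less than $1$, then $x\in\Omega_f$.
\end{enumerate}
\end{lm}

\begin{proof}
The Taylor series converges to $f$ on $\Omega$, and $\rho(\zeta x)=|\zeta|\rho(x)$. So $\Omega_f$ is balanced and contains $\Omega$. Let $E$ be a finite dimensional subspace and $L$ a compact subset of $\Omega_f\cap E$, and choose $r>1$ with $r^2L\subset\Omega_f$. The functions $|f_n|^{1/n}$ are plurisubharmonic and locally uniformly bounded on $E$, and their upper limit is at most $1$ on $\Omega_f\cap E$. By Hartogs' lemma they are at most $r$ on $r^2L$ for large $n$, that is, $|f_n|\le r^{-n}$ on $L$. Hence $\sum_nf_n$ is holomorphic on every finite dimensional section of $\Omega_f$. Now (a) follows from Zorn's theorem (\cite{Z}; see also \cite[\S 36]{M}): a function on a domain in a Banach space is holomorphic if it is holomorphic on complex lines and bounded near one point.

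\medskip

For (b), consider the polynomials in one variable
$$\varphi_n(\zeta)=\int_{K_k}f_n(x+\lambda\zeta y)\,d\mu_k(y),$$
and note that $\varphi_n(0)=f_n(x)$. The points in \eqref{inside} form a compact set $L$. The balanced hull of $t^{-1}L$ is a compact subset of $\Omega$, so $|f|$ is bounded on it by some $M$. Cauchy's inequality gives
$$|\varphi_n(\zeta)|\le Mt^n\qquad\text{for }|\zeta-1|\le\delta.$$
On the other hand, Lemma \ref{block}(c) gives
$$|\varphi_n(\zeta)|\le b^n(\|x\|+\lambda|\zeta|\epsilon_k)^n\le b^n(\|x\|+2\lambda)^n\qquad\text{for }|\zeta-1|\le1/\epsilon_k.$$
Apply Hadamard's three circles theorem with center $1$ and radii $\delta<1<1/\epsilon_k$. We get
$$|f_n(x)|\le(Mt^n)^{1-\alpha}\big(b(\|x\|+2\lambda)\big)^{n\alpha},$$
and \eqref{three} follows. Since $L$ is compact, \eqref{inside} remains true for all points close to $x$, which gives the last assertion.
\end{proof}

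\begin{thm}\label{main}
The separable reflexive Banach space $X$ contains balanced domains $\Omega_1$, $\Omega_2$ and $\Omega_3$ with the following properties.
\begin{enumerate}
\item $\Omega_1$ is bounded and satisfies {\rm(II)}, so it is a domain of holomorphy, but it is not a domain of existence.
\item $\Omega_2$ is a bounded domain of holomorphy, and there is a point $x^0\in\partial\Omega_2$ such that every holomorphic function on $\Omega_2$ extends holomorphically to some domain containing $\Omega_2\cup\{x^0\}$. So $\Omega_2$ does not satisfy {\rm(II)}.
\item $\Omega_3$ is polynomially convex and $\Omega_3\ne X$, but every holomorphic function on $\Omega_3$ extends to an entire function. So $\Omega_3$ is holomorphically convex and is not a domain of holomorphy.
\end{enumerate}
\end{thm}

\begin{proof}
Put $R=4\kappa+4$. In the first two parts we use Lemma \ref{extend} with $\delta=1/10$, so that $\alpha$ equals $\alpha_k=1/(1+3^k)$. For $y\in K_k$ and $|\zeta-1|\le1/10$, Lemma \ref{block}(b) gives
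\begin{equation}\label{drop}
[P_k(e_k+\zeta y)]=|\zeta^2-1|^{p/2}<2^{-p}.
\end{equation}
Note also that if $\|x\|=R$ and $x^*$ is a norm one functional with $x^*(x)=R$, then $1/(R-x^*)$ is holomorphic on the open ball of radius $R$ and tends to infinity at $x$.

\medskip

(1) Let
$$\Omega_1=\{x\in X:\|x\|<R\text{ and }[P_k(x_k)]<1\text{ for all }k\}.$$
Since $[P_k(x_k)]\le\|x_k\|^p$, near any given point all but finitely many of these conditions hold automatically. So $\Omega_1$ is open, and at a boundary point $x$ either $\|x\|=R$ or $[P_k(x_k)]=1$ for some $k$. The preceding observation and Lemma \ref{barrier}(b) show that $\Omega_1$ satisfies (II).

Let $f$ be holomorphic on $\Omega_1$. By \eqref{drop}, and since $1+2\kappa<R/2$, condition \eqref{inside} holds with $x=e_k$, $\lambda=1$ and $t=\frac12$. The right side of \eqref{three} is then $2^{\alpha_k-1}(3b)^{\alpha_k}$, which tends to $\frac12$. Thus $e_k\in\Omega_f$ for all large $k$. As $e_k\notin\Omega_1$, the function $f$ continues beyond $\Omega_1$.

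\medskip

(2) The function $x\mapsto\sum_k[P_k(x_k)]$ is continuous, because the series converges uniformly on compact sets. Let
$$\Omega_2=\Big\{x\in X:\|x\|<R\text{ and }\sum_{k=1}^\infty[P_k(x_k)]<1\Big\},$$
and define $U_m\supset\Omega_2$ in the same way, using only the first $m$ terms of the sum. As in (1), each $U_m$ satisfies (II), and so it is a domain of holomorphy. By homogeneity, $\Omega_2$ is the interior of $\bigcap_mU_m$. Hence a domain $\Omega'$ that is not contained in $\Omega_2$ is not contained in $U_m$ for some $m$. If all holomorphic functions on $\Omega_2$ continued from an open set $W\subset\Omega_2\cap\Omega'$ to $\Omega'$, the same would be true of all holomorphic functions on $U_m$, which is impossible. So $\Omega_2$ is a domain of holomorphy.

The unit vector $x^0=\sum_k2^{-k/p}e_k$ satisfies $\sum_k[P_k(x^0_k)]=1$, so it lies on $\partial\Omega_2$. For $y\in K_k$ and $|\zeta-1|\le1/10$, it follows from \eqref{drop} that the sum defining $\Omega_2$ is less than $1-2^{-k-1}$ at the point $x^0+2^{-k/p}\zeta y$. This point also has norm less than $R/2$. Thus \eqref{inside} holds with
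$$x=x^0,\qquad\lambda=2^{-k/p},\qquad t=(1-2^{-k-1})^{1/p}>\tfrac12.$$
Given a holomorphic function $f$ on $\Omega_2$, the logarithm of the right side of \eqref{three} is at most $-2^{-k-3}+3^{-k}\log(3b)$. This is negative for large $k$, so $x^0\in\Omega_f$.

\medskip

(3) Choose a sequence $(g_k)_k$ that is dense in the closed unit ball of $C(S)$, has $g_1=1$, and repeats each of its terms infinitely often. Define
$$Q(x)=\sum_{k=1}^\infty g_kP_k(x_k)\in L_{p/2}(S),\qquad\Omega_3=\{x\in X:[Q(x)]<1\}.$$
The $m$th partial sum $Q_m$ is a continuous $2$-homogeneous polynomial from $X$ to $C(S)$. By Lemma \ref{block}(a) the series converges, and $[Q(x)-Q_m(x)]\le\sum_{k>m}\|x_k\|^p$. So $Q_m\to Q$ uniformly on compact sets, $Q$ is continuous, and $\Omega_3$ is a balanced domain. It does not contain $e_1$, since $Q(e_1)=-1$. If $L\subset\Omega_3$ is compact and $x\in\widehat L$, then Lemma \ref{barrier}(a) gives
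$$[Q(x)]=\lim_{m\to\infty}[Q_m(x)]\le\lim_{m\to\infty}\max_{y\in L}[Q_m(y)]=\max_{y\in L}[Q(y)]<1.$$
Hence $\Omega_3$ is polynomially convex.

Let $f$ be holomorphic on $\Omega_3$, and fix $x\in X$ and $t>0$. Since $C(S)$ is dense in $L_{p/2}(S)$, there are $\lambda>0$ and a term $g$ of the sequence $(g_k)_k$ such that $[Q(x)+\lambda^2g]<t^p/3$. Choose $0<\delta<1$ so that $\lambda^p|\zeta^2-1|^{p/2}<t^p/3$ for $|\zeta-1|\le\delta$. Suppose that $g_k=g$, $y\in K_k$ and $|\zeta-1|\le\delta$. Then
$$Q(x+\lambda\zeta y)=\big(Q(x)+\lambda^2g\big)+\lambda^2(\zeta^2-1)g+2\lambda\zeta gB_k(x_k,y).$$
Polarization in Lemma \ref{block}(a) gives $[B_k(u,w)]\le2(\|u\|\|w\|)^{p/2}$ for $u,w\in X_k$. Therefore
$$[Q(x+\lambda\zeta y)]<\tfrac23t^p+2(4\lambda\kappa\|x_k\|)^{p/2}.$$
Since $\|x_k\|\to0$, condition \eqref{inside} holds for infinitely many $k$, with $x$, $\lambda$, $t$ and $\delta$ fixed. As $k\to\infty$ the exponent $\alpha$ tends to $0$, so \eqref{three} gives $\rho(x)\le t$. But $x$ and $t$ were arbitrary. Thus $\rho=0$ and $\Omega_f=X$, and $f$ is the restriction of an entire function.
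\end{proof}

\begin{re}
There is also a bounded polynomially convex domain in $X$ that is not a domain of holomorphy, namely $\Omega=\{x\in\Omega_3:\|x\|<R\}$. Indeed, let $W$ be the set of $x$ with $\|x\|<2$ and $[Q(x)+1]<2^{-p}/3$, which is an open neighborhood of $e_1$. The last paragraph of the proof, with $g=1$, $\lambda=1$ and $t=\frac12$, shows that $\rho\le\frac12$ on $W$ for every holomorphic function on $\Omega$. So all these functions extend to the balanced hull of $\Omega\cup W$.
\end{re}

\begin{re}
Holomorphically convex domains are pseudoconvex, so part (3) implies the weaker statement that the Levi problem has a negative answer in $X$. The obstruction cannot be seen in the hulls of compact sets, even by measuring distances. If $L\subset\Omega_3$ is compact, then $\widehat L$ and $L$ are at the same distance from $X\setminus\Omega_3$, because $\widehat{L+x}=\widehat L+x$ for all $x\in X$.
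\end{re}

\begin{re}
By a theorem of Grothendieck, a reflexive space with the approximation property has the metric approximation property. So by \cite{GK} and \cite{N}, conditions (I)--(IV) are equivalent in every separable reflexive space with the approximation property, and $X$ must fail that property. We do not know whether the four conditions are equivalent in every separable space that has the approximation property but not the bounded approximation property.
\end{re}

\end{document}
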